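# Testing whether a polynomial ideal is prime is EXPSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is EXPSPACE-complete to decide whether given integer polynomials generate a prime ideal of ℂ[x₁,…,xₙ]. The same holds for deciding whether they generate a radical ideal. The best previous lower bound for primality was coNP-hardness. Our lower bound holds over every field, for generators of degree at most two, and under the promise that the scheme is integral apart from at most one embedded point of length one.

## 1. Introduction

### Previous results

Ideal membership has been known to be EXPSPACE-hard since Mayr and Meyer [MM]. The complexity of ideal *primality* has remained open. Garg, Oliveira and Saxena [GOS] give the state of the art:

- Primality is coNP-hard, and the best general upper bound is EXPSPACE.
- For ideals promised to be radical it is in PSPACE, by Bürgisser and Scheiblechner [BS].
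- Under GRH it is in Σ₃ᵖ ∩ Π₃ᵖ for radical ideals and for equidimensional Cohen–Macaulay ideals.

For testing radicality, [GOS] report no method better than computing the radical, and ask whether the decision problem might be easier. Helmer and Tsigaridas [HT] give a test whose cost depends on the geometry of the input.

The Mayr–Meyer ideals do not settle these questions. Their complexity comes from embedded components [BM], whereas a reduction to primality must produce no embedded component at all for one of the two answers.

### New results

**Theorem 1.** For every language 𝓛 in EXPSPACE there is a polynomial-time algorithm that maps a word w to a list of integer polynomials of degree at most 2 with the following property. Over every field k, the ideal I that they generate has prime radical, and

$$\dim_k \sqrt I/I=\begin{cases}1& w\in\mathcal L,\\ 0& w\notin\mathcal L.\end{cases}$$

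EXPSPACE is closed under complement. So, over every field, it is EXPSPACE-hard to decide whether an ideal is prime, radical, primary, or free of embedded primes.

**Theorem 2.** Given integer polynomials, written out or as circuits, deciding whether they generate a prime ideal of ℂ[x₁,…,xₙ] is EXPSPACE-complete under polynomial-time many-one reductions. So is deciding whether they generate a radical ideal.

By the space hierarchy theorem, neither problem is in PSPACE. In particular, the upper bounds that [BS] and [GOS] prove for special classes cannot extend to all ideals.

The main work is a lower bound for checking that a given list of syzygies is complete.

**Theorem 3.** For every 𝓛 in EXPSPACE there is a polynomial-time algorithm that maps w to matrices α, β over a polynomial ring ℤ[x], with entries of degree at most 2 and αβ = 0, with the following property. Over every field k, the dimension of ker α / im β is 1 if w ∈ 𝓛 and 0 otherwise.

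### Method

We start from Kayser's reduction of ideal membership to subalgebra membership [K]. She multiplies the generators by a tag variable t and recovers the original linear problem as the part of t-degree one of k[x, tf₁,…,tfₛ]. We use this idea, placing a linear problem in one degree of a tag grading, twice. The new difficulty is that a membership query sees only one degree, while primality sees them all.

In §2 we combine the tag with the Rees-like algebras of McCullough and Peeva [MP] to turn exactness into primality.

In §3 we store data in the top degree of tag variables, in a way that creates no unwanted middle homology in any other degree. Sections 4 and 5 use this to replace twelve counters of range e² by twelve counters of range e, at the cost of a constant number of variables. Repeated squaring of counter ranges goes back to Lipton [L] and [MM]. Section 6 completes the lower bound, and §7 proves the upper bounds.

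### Conventions

Fix a field k. All constructions have integer coefficients and do not depend on k. Identities such as ∂² = 0 therefore hold over ℤ, by the case k = ℚ.

A *based complex* is a complex C₂ → C₁ → C₀ of finite free modules over a polynomial ring R over k, with chosen bases. The basis elements are its *cells*. For any complex, H(C) denotes H₁(C). To *truncate* a complex is to discard its terms outside degrees 0, 1, 2. This does not change H. We write [e] = {0,…,e−1}.

## 2. From exactness to primality

**Proof of Theorem 1 from Theorem 3.** Put S = k[x]. Take one tag $t_a$ for each row of α. Take variables $y_j$ of weight 1, one for each column of α. Also take variables $u_{ab}$ of weight 2 and $v_{abc}$ of weight 3, symmetric in their row indices. Elements of S have weight 0. Define a graded S-algebra map π: S[y,u,v] → S[t] by

$$y_j\mapsto\sum_a\alpha_{aj}t_a,\qquad u_{ab}\mapsto t_at_b,\qquad v_{abc}\mapsto t_at_bt_c .$$

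Let I be generated by the following elements of ker π:

1. all differences of two monomials in u, v of weight at most 6 that have the same image;
2. all $y_iy_j-\sum_{a,b}\alpha_{ai}\alpha_{bj}u_{ab}$, all $y_ju_{bc}-\sum_a\alpha_{aj}v_{abc}$, and all $y_jv_{bcd}-\sum_a\alpha_{aj}u_{ab}u_{cd}$;
3. $\sum_j\beta_{jl}y_j$ for each column l of β.

Let Q = S[y,u,v]/I and consider the induced map Q → S[t]. In weight 0 it is the identity of S. In weight 1 it is the map from coker β induced by α, so its kernel is ker α / im β.

In each weight d ≥ 2 it is injective. Indeed, relations (2) remove the y's from every monomial of weight d. Relations (1) replace two v's by three u's, leaving d mod 2 factors v. They also allow any exchange of indices between two factors. Hence monomials in u, v with the same image are equal in Q, and $Q_d$ is spanned over S by elements that map to distinct monomials in t.

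The kernel 𝔫 of Q → S[t] is thus ker α / im β, concentrated in weight 1. Therefore 𝔫² = 0. Since Q/𝔫 is a domain, √I is prime and √I/I = 𝔫.

There are polynomially many generators, of degree at most 5. Introducing new variables for products of two variables reduces their degrees to at most 2 without changing Q. ∎

## 3. Templates and compression

Fix e ≥ 2 and a finite set Σ of *slots*. A *constraint* is a condition on the values in [e] of one, two or three specified slots, called its *scope*.

A *template* is a based complex G over R in which every cell γ carries a set $V_\gamma\subseteq\Sigma$ and a finite set $K_\gamma$ of constraints with scopes in $V_\gamma$. We require

$$V_{\gamma'}\subseteq V_\gamma\quad\text{and}\quad K_{\gamma'}\subseteq K_\gamma$$

whenever γ′ occurs in $\partial\gamma=\sum g_{\gamma\gamma'}\gamma'$.

The *realization* |G| has a cell (γ,n), of degree deg γ, for every solution $n\in[e]^{V_\gamma}$ of $K_\gamma$. Its differential is

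$$\partial(\gamma,n)=\sum g_{\gamma\gamma'}\,(\gamma',n|_{V_{\gamma'}}).$$

A cell of |G| may hold data in every slot. We now construct a complex with the same H whose cells hold data in at most six slots.

### Boxes

Let A = k[z,z′]/(z,z′)ᵉ. Identify the monomial $z^l z'^{\,e-1-h}$ with the nonempty interval [l,h] ⊆ [e]. Then 1 is the full interval, multiplication by z raises l, and multiplication by z′ lowers h. The monomials of top degree are the *points* [l,l], and both variables kill them. Let Ā be the graded quotient ring of A in which all points are identified with [0,0].

Take a pair of tag variables for each slot, and put $P=k[z_s,z'_s:s\in\Sigma]$. Grade P by $\mathbb N^\Sigma$, and call this degree the *weight*. For V ⊆ Σ, define the graded P-module

$$L_V=\bigotimes_{s\in V}A\ \otimes\ \bigotimes_{s\notin V}\bar A .$$

It has a basis of *V-boxes*. A V-box has one interval, its *side*, in each slot, and the only point allowed outside V is [0,0]. A variable sends a box to a box or to zero. For V′ ⊆ V, the quotient map $L_V\to L_{V'}$ sends boxes to boxes.

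The set $K_\gamma^+$ of *tests* of γ consists of $K_\gamma$ together with one additional, always true, constraint with scope {s} for each s ∈ Σ. A box *passes* a test if its sides in the scope are all points and these points satisfy the constraint. Otherwise it *fails*. The $V_\gamma$-boxes that pass all tests of γ correspond exactly to the solutions of $K_\gamma$.

### The compressed complex

Define a based complex G♯ over R ⊗ P as follows. Its cells are the tuples (γ,J,m,ω) satisfying these conditions:

- γ is a cell of G, $J\subseteq K_\gamma^+$, and |J| ≤ deg γ.
- m is a $V_\gamma$-box that fails every test in J.
- ω is a set of variables of P.
- The *degree* deg γ − |J| + |ω| is at most 2.
- At most six slots are *active*. A slot is active if its side in m is not the full interval, or if one of its variables lies in ω.

The differential is

$$
\begin{aligned}
\partial(\gamma,J,m,\omega)={}&\sum_{\gamma'}g_{\gamma\gamma'}(\gamma',J,m',\omega)+\sum_{\kappa\in K_\gamma^+\setminus J}\pm(\gamma,J\cup\{\kappa\},m,\omega)\\
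&+\sum_{y\in\omega}\pm\big(y\cdot(\gamma,J,m,\omega\setminus y)-(\gamma,J,ym,\omega\setminus y)\big).
\end{aligned}\tag{1}
$$

Here m′ is the image of m in $L_{V_{\gamma'}}$, and a tuple that is not a cell is read as zero. The signs are the usual ones for the total complexes in the proof below, after ordering the tests and the variables. They depend on γ only through deg γ.

**Lemma 4.** G♯ is a complex, and H(G♯) ≅ H(|G|) as vector spaces.

*Proof.* **Step 1: coresolve and truncate.** For $J\subseteq K_\gamma^+$, the boxes that pass at least one test in J span a submodule of $L_{V_\gamma}$. Let $L_{\gamma,J}$ be the quotient. Form the cochain complex

$$D(\gamma)^j=\bigoplus_{|J|=j}L_{\gamma,J},$$

whose differential is the alternating sum of the quotient maps.

As a complex of vector spaces, D(γ) is a direct sum over boxes. The summand of a box is the augmented cochain complex of the simplex on the tests that it fails. This summand is acyclic unless the box fails no test. So D(γ) has cohomology only in degree 0, with the solutions of $K_\gamma$ as a basis.

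Suppose $V_{\gamma'}\subseteq V_\gamma$ and $K_{\gamma'}\subseteq K_\gamma$. Define D(γ) → D(γ′) on the summand J to be the quotient map if $J\subseteq K_{\gamma'}^+$, and zero otherwise. These are weight-preserving P-linear chain maps, compatible with composition. On H⁰ they induce restriction of solutions.

Multiplying these maps by the coefficients $g_{\gamma\gamma'}$ makes $\bigoplus_\gamma R\otimes D(\gamma)$ a double complex. Its total complex, with $R\otimes L_{\gamma,J}$ in degree deg γ − |J|, is quasi-isomorphic to |G|. Let M be its truncation. Then H(M) ≅ H(|G|), and M has no terms of negative degree.

**Step 2: resolve.** For $L=L_{\gamma,J}$, let

$$F(L)=P\otimes L\otimes\textstyle\bigwedge^\bullet k^{2|\Sigma|}$$

be the Koszul complex of the operators y⊗1 − 1⊗y on P ⊗ L, where y runs over the variables of P. These operators form a regular sequence with quotient L. So F(L) is a free resolution of L over P, natural in L.

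Give the basis element m⊗ω the sum of the weights of m and of the variables in ω. The support of this weight is the set of active slots. Let F′(L) be the P-span of the basis elements with at most six active slots. It is a subcomplex, natural for weight-preserving maps.

We claim that

$$H_i\big(F(L)/F'(L)\big)=0\qquad(i\le 2).\tag{2}$$

Filter the quotient by the total weight of its basis elements. The terms y⊗1 lower this weight, and the terms 1⊗y preserve it. The i-th homology of the associated graded complex is therefore

$$\bigoplus_{|\operatorname{supp}\lambda|>6}P\otimes\operatorname{Tor}_i^P(L,k)_\lambda .$$

It suffices to show that each weight of $\operatorname{Tor}^P_i(L,k)$ involves at most 3i slots.

Write $L=L'\otimes\bigotimes_{s\notin V_\gamma}L_s$. The factor L′ is the polynomial ring on the slots of $V_\gamma$ modulo monomials that each involve at most three slots. By Taylor's resolution [E, Exercise 17.11], each weight of its i-th Tor is the weight of a least common multiple of i of these monomials. Such a weight involves at most 3i slots. Each $L_s$ is a graded quotient of $k[z_s,z_s']$, so its Tor₀ has weight zero and its higher Tors involve only the slot s. The Künneth formula now gives the bound 3i, proving (2).

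**Step 3: assemble.** Apply F and F′ to the summands of M, extend R-linearly, and take total complexes. The complex Tot F(M) is quasi-isomorphic to M. By (2), and because M has no negative terms, Tot F(M)/Tot F′(M) has no homology in degrees at most 2. Hence H(Tot F′(M)) ≅ H(M). The truncation of Tot F′(M) is G♯. ∎

## 4. Obtaining a template from an atlas

The differential of a realization can only forget data. A Čech construction brings more general differentials into this form.

An *atlas* of a based complex C is a finite family $(C(u))_{u\in U}$ of subcomplexes spanned by cells, called *charts*, such that every cell lies in some chart. We also fix an ordered set of *names*. Each chart comes with a surjection from a subset of the names onto its cells.

Let ∅ ≠ T ⊆ {1,2,3} and $\mathbf u=(u_t)\in U^T$. Put $C(\mathbf u)=\bigcap_{t\in T}C(u_t)$. The *shape* of **u** records:

- which names are used in each chart $C(u_t)$;
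- which pairs (t, name) denote the same cell;
- the degrees and boundaries of the cells of each chart, expressed in names.

A *coding* of the atlas consists of sets of slots $V_T$ that increase with T, injective *codes* $U^T\to[e]^{V_T}$ that commute with restriction to smaller T, and constraint sets K(**u**) with scopes in $V_T$. We require:

- **(a)** For ∅ ≠ T′ ⊆ T, the set $K(\mathbf u|_{T'})$ consists of the members of K(**u**) with scope in $V_{T'}$.
- **(b)** The solutions of K(**u**) are exactly the codes of those $\mathbf u'\in U^T$ with K(**u**′) = K(**u**).
- **(c)** T and K(**u**) determine the shape of **u**.

Consider the triples (T,**u**,b), where b is a cell of C(**u**). Give such a triple degree deg b + |T| − 1, and set

$$\partial(T,\mathbf u,b)=(T,\mathbf u,\partial b)+(-1)^{\deg b}\sum_{t\in T}\pm\,(T\setminus t,\mathbf u|_{T\setminus t},b).\tag{3}$$

The sum has the simplicial signs and is omitted when |T| = 1. The *label* of the triple is (T, K(**u**), ν), where ν is the first name of b in the chart $C(u_{\min T})$.

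**Lemma 5.** Formula (3) makes the labels of degree at most 2 into a template G, in which (T,K,ν) carries $V_T$ and K. Moreover H(|G|) ≅ H(C).

*Proof.* Let Č be the complex spanned by all triples. Map it onto C by sending (T,**u**,b) to b if |T| = 1, and to zero otherwise. Filter both complexes by deg b.

For a cell b, the set $U_b=\{u:b\in C(u)\}$ is nonempty. The graded piece of Č belonging to b is the chain complex of the join $U_b*U_b*U_b$ of three discrete sets, shifted by deg b. It maps to Rb by the augmentation. The augmented chain complex of this join is a shift of the third tensor power of the surjection $R^{U_b}\to R$. So the join has reduced homology only in degree 2. Consequently the kernel of Č → C has no homology in degrees 0 and 1, and H(Č) ≅ H(C).

By (a) and (c), the coefficients and labels on the right of (3) depend only on the label on the left. This defines the differential of G, and (a) gives the required inclusions. By (b), the triples with label (T,K,ν) correspond to the solutions of K. Thus |G| is the truncation of Č. Finally, every label has a solution, so ∂² = 0 in Č implies ∂² = 0 in G. ∎

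## 5. Taking the square root of the counter range

The *type* of a tuple u with entries in [E] is the set of all true statements among

$$u_i<u_j,\qquad u_i=u_j,\qquad u_i+1=u_j,\qquad u_i=0,\qquad u_i=E-1$$

and their negations. We need two facts.

**(T1)** Suppose E = e², and write each entry as x = ex¹ + x⁰ with digits x¹, x⁰ ∈ [e]. Then each statement above is a Boolean combination, independent of e, of such statements about the digits. Order is lexicographic, and x + 1 = y is equivalent to

$$(x^1=y^1\wedge x^0+1=y^0)\ \vee\ (x^1+1=y^1\wedge x^0=e-1\wedge y^0=0).$$

The other cases are immediate.

**(T2)** The set of types of N-tuples in [e] is the same for all e ≥ 2N+3. Indeed, a type specifies the order of the entries together with 0 and e−1, and it specifies which of the at most N+1 gaps have length at least 2. For such e there is at least one long gap, and long gaps can be resized freely.

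A *move* is a formal map [E]¹² → [E]¹² each of whose coordinates is one of

$$0,\qquad u_i,\qquad \min(u_i+1,E-1),\qquad \max(u_i-1,0).$$

The set Φ of moves is finite, is independent of E, and contains the identity.

A *counter complex of range E* is a based complex whose cells are certain pairs (q,u), with q in a finite set of *states* and u ∈ [E]¹². It is described by a *rule*. Given only q and the type of u, the rule says whether (q,u) is a cell. If it is, the rule gives its degree and a list of triples (c,q′,χ) such that

$$\partial(q,u)=\sum c\cdot(q',\chi u).$$

Here χ ∈ Φ, each (q′,χu) is a cell of degree one less, and each c is ±1 or ± a variable.

**Proposition 6.** Let C be a counter complex of range e², where e ≥ 2. There is a counter complex C′ of range e with H(C′) ≅ H(C) and the following properties. All constants are absolute.

1. C′ uses O(1) additional variables.
2. Its states are pairs (q,ξ), where q is a state of C and ξ lies in a fixed finite set.
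3. Its rule at a state (q,ξ) is computed from at most one evaluation of the rule of C at q. Each triple returned yields at most one new triple, and O(1) further triples are added. Apart from copying old states and coefficients, the computation uses only finite tables, which depend only on min(e,e₀) for a constant e₀.

*Proof.* **The atlas.** Let U = [e²]¹². Let C(u) be spanned by all cells of degree 2 of the form (q,u), all cells of degree 1 of the form (q,φu), and all cells of degree 0 of the form (q,ψφu), where φ,ψ ∈ Φ. These are subcomplexes, and they cover C.

Use (q,φ,ψ) as a name for the cell (q,ψφu). We require ψ = id in degree 1 and φ = ψ = id in degree 2. Order the names with a given q by a fixed order on Φ².

**The coding.** Put $\hat u=(\psi\varphi u)_{(\varphi,\psi)\in\Phi^2}$. The code of u is the list of the N₀ = 24|Φ|² base-e digits of û. Put $V_T=T\times[N_0]$ and code tuples componentwise. Let K(**u**) be the type of the code of **u**, regarded as a set of constraints.

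Condition (a) is clear. By (T1), K(**u**) determines the type of $(\hat u_t)_{t\in T}$. The graph of a move is a Boolean combination of the statements that define types, and hence so is the property of having the form û. A tuple with the same type as a code is therefore itself a code. This proves (b).

The type of $(\hat u_t)_{t\in T}$ determines the types of all the tuples $\psi\varphi u_t$ and all equalities between them. With the rule of C, it therefore determines the names in use, their degrees, and their coincidences. It also determines boundaries. A triple (c,q′,χ) contributes the name (q′,χ,id) to the boundary of a cell (q,id,id) of degree 2. It contributes the name (q′,φ,χ) to the boundary of a cell (q,φ,id) of degree 1. This proves (c).

Let G be the template given by Lemma 5, and put C′ = G♯. Lemmas 4 and 5 give H(C′) ≅ H(C). There are 3N₀ slots, which proves property 1.

**C′ is a counter complex.** Represent a cell (γ,J,m,ω) by the state (γ,J,ω,σ), where σ is its set of active slots. The twelve counters hold the endpoints of the at most six sides of m in σ, in slot order, followed by zeros. Since γ = (T,K,(q,φ,ψ)), everything in the state except q ranges over a fixed finite set. This proves property 2.

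Given the state, the type of the counters determines whether they represent a cell. It tells us whether each pair of counters is an interval, a point, the point [0,0], or the full interval. It also tells us which tests are passed, because the constraints are statements of the kind that types record. A test whose scope contains an inactive slot always fails, since e ≥ 2.

Each term in (1) is obtained by some of the following operations:

- resetting points to [0,0];
- raising a left endpoint or lowering a right endpoint;
- deleting a slot that has become inactive and closing up the list.

The result is given by a move. The state and the type determine both this move and the new state.

They also determine whether the term is a cell. The only case that needs comment is the box ym. If multiplication by y turns a side into a point, that point is one of the old endpoints, or is reset to 0. So the old type determines which tests ym passes.

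**Computing the rule.** By (T1) and (T2), a table depending only on min(e,6N₀+3) decides whether K is the type of a code. If it is, read from K the type of $\psi\varphi u_{\min T}$, and evaluate the rule of C at q and this type. This tells us whether $b=(q,\psi\varphi u_{\min T})$ is a cell, and gives its degree and boundary list.

All names of a given cell have the same state. Hence K and deg b determine whether the given name is allowed and first, whether b lies in the other charts, and its first names there. They likewise determine the first name of each boundary term from that term's state and move.

Formulas (3) and (1) now give at most one term for each old triple. They give O(1) further terms, because the numbers of slots and tests are bounded. This proves property 3. ∎

## 6. Proof of Theorem 3

Throughout this section, "polynomial" means polynomial in |w|.

### 6.1. The initial complex

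We use the standard simulation of space-bounded Turing machines by counter machines [FMR], which also underlies [MM]. From w one can compute in polynomial time a polynomially bounded integer m and a deterministic three-counter machine with the following properties. Its instructions are increments, decrements and zero tests. Started with zero counters, it keeps them below $2^{2^m}$, and it reaches its accepting state if and only if w ∈ 𝓛.

We may assume that the machine has at most $2^{2^m}$ states. Put n = m+2 and $E=2^{2^n}$. A run that stops on acceptance repeats no configuration, so it has fewer than E steps.

Add a fourth counter as a clock, and consider all configurations with counters in [E]. Define a partial function f on them. If the state is accepting, f returns the initial configuration, with clock zero. Otherwise f performs one step and increments the clock. It is undefined if no step applies or if a counter would leave [E].

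Every cycle of f passes through the initial configuration, because all other steps increase the clock. So f has exactly one cycle if w ∈ 𝓛, and none otherwise.

Let C₁ and C₀ both have the configurations as a basis over k, and let C₂ = 0. Put ∂c = c − f(c), reading an undefined value as zero. With eight more counters fixed at zero, this is a counter complex of range E.

A vector fixed by f lies in the image of every power of f, so it is supported on the cycles. It is constant along each cycle. Therefore dim H(C) is 1 if w ∈ 𝓛 and 0 otherwise.

Apply Proposition 6 n times. We obtain a counter complex of range 2 in O(n) variables with the same H. Its states consist of an original state and n records of constant size. Its boundary lists have O(n) terms. By property 3, its rule can be evaluated in polynomial time.

Call a based complex depending on w *succinct* if it has polynomially many variables, its cells are strings of polynomial length, and in polynomial time one can recognize cells and compute their degrees and boundary lists. The complex just obtained is succinct. It remains to reduce its exponential number of cells.

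### 6.2. Shortening the boundaries

**Lemma 7.** Let C be succinct, with boundary lists of at most s terms whose coefficients are ±1 or ± a variable. There is a succinct complex C̃ with H(C̃) ≅ H(C) whose boundary lists have at most five terms. Each of its coefficients is an integer of absolute value at most max(1,s²) times a monomial of degree at most 2.

*Proof.* We introduce cells for partial sums. Order the elements μv, where μ is a monomial and v is a cell of degree 0, first by v and then lexicographically by μ. Multiplication by a monomial preserves this order. Keep all cells of degree 0.

Let b be a cell of degree 1. Collect like terms and write $\partial b=\tau_{b,1}+\dots+\tau_{b,m_b}$ in increasing order. Replace b by cells $p_{b,j}$ of degree 0 and cells $h_{b,j}$ and $\tilde b$ of degree 1, where $1\le j\le m_b$. With $p_{b,0}=0$, set

$$\partial h_{b,j}=p_{b,j}-p_{b,j-1}-\tau_{b,j},\qquad \partial\tilde b=p_{b,m_b}.$$

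Now let a be a cell of degree 2, with $\partial a=\sum_{i=1}^r c_ib_i$. If r = 0, keep a. Otherwise let $w_1<\dots<w_m$ be the elements μv that occur in at least one $c_i\partial b_i$. Define:

- $\tau_{i,l}$, the $w_l$-term of $\sum_{i'\le i}c_{i'}\partial b_{i'}$, so that $\tau_{0,l}=\tau_{r,l}=0$;
- j(i,l), the number of terms of $c_i\partial b_i$ up to and including $w_l$, with j(i,0) = 0;
- $\eta_{i,l}$, equal to $h_{b_i,j(i,l)}$ if j(i,l) > j(i,l−1), and to zero otherwise.

Replace a by the following cells, which carry a as a suppressed index. Here 1 ≤ l ≤ m, and symbols outside the stated ranges mean zero.

| Cell | Range of i | Degree | Boundary |
|---|---|---|---|
| $p_{i,l}$ | 0 < i < r | 0 | 0 |
| $h_{i,l}$ | 0 < i < r | 1 | $p_{i,l}-p_{i,l-1}-\tau_{i,l}$ |
| $g_{i,l}$ | 1 ≤ i ≤ r | 1 | $p_{i,l}-p_{i-1,l}-c_i\,p_{b_i,j(i,l)}$ |
| $f_i$ | 0 < i < r | 1 | $p_{i,m}$ |
| $X_{i,l}$ | 1 ≤ i ≤ r | 2 | $g_{i,l}-g_{i,l-1}-h_{i,l}+h_{i-1,l}+c_i\eta_{i,l}$ |
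| $Y_i$ | 1 ≤ i ≤ r | 2 | $f_i-f_{i-1}-g_{i,m}-c_i\tilde b_i$ |

In $\partial^2X_{i,l}$ the p's cancel. What remains is $\tau_{i,l}-\tau_{i-1,l}$ minus the $w_l$-term of $c_i\partial b_i$, which is zero. Also $\partial^2Y_i=0$, because $j(i,m)=m_{b_i}$. So C̃ is a complex. It is succinct and satisfies the stated bounds.

Telescoping shows that

$$v\mapsto v,\qquad b\mapsto\tilde b-\sum_jh_{b,j},\qquad a\mapsto-\sum_iY_i-\sum_{i,l}X_{i,l}$$

defines an injective chain map C → C̃, where a cell a that was kept maps to itself. The quotient has a basis consisting of the pairs

$$(h_{b,j},p_{b,j}),\qquad(h_{i,l},p_{i,l}),\qquad(X_{i,l},g_{i,l}),\qquad(Y_i,f_i)\ \ (i<r).$$

Take these four families in the order shown, and take each family in order of increasing indices. This filters the quotient by subcomplexes. In each successive quotient, the first member of a pair maps to the second. The quotient C̃/C is therefore acyclic. ∎

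### 6.3. One last compression

Apply Lemma 7 to the complex from §6.1. Let U be the set of cells of C̃, encoded as bit strings of a common length.

For u ∈ U, let the chart C̃(u) be spanned by u, the cells listed in ∂u, and the cells listed in their boundaries. It has at most 1 + 5 + 25 = 31 cells. Name them 1, 2, … in order of first appearance.

The coefficients come from a set of polynomial size, so the shape of one chart takes O(log(|w|+2)) bits. The coincidences between two charts take O(1) bits. By succinctness, we can construct in polynomial time two Boolean circuits of fan-in two, whose outputs are non-input gates:

- 𝒳 takes a string, reports whether it lies in U, and if so outputs the shape of its chart.
- 𝒴 takes two elements of U and outputs the table of coincidences between their charts.

Take copies $\mathcal X_t$ for t = 1, 2, 3. For t < t′, take a copy $\mathcal Y_{tt'}$ that reads the inputs of $\mathcal X_t$ and $\mathcal X_{t'}$. The slots are the input bits and gates of these circuits, and e = 2. Let $V_T$ consist of the slots of the copies whose indices lie in T.

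The code of $\mathbf u\in U^T$ lists the values of these slots on input **u**. Let K(**u**) consist of the gate equations of these copies, together with unary constraints fixing each output bit to its value on **u**. Every scope has size at most three.

Conditions (a) and (c) hold by construction. A solution of K(**u**) is a correct evaluation of the circuits on elements of U that gives the same outputs as **u**. This is condition (b). Lemma 5 therefore gives a template G with H(|G|) ≅ H(C̃).

There are only polynomially many possible output strings, but we may be unable to tell which of them occur. So we list them all. For every T and every assignment to the outputs that reports membership in U, form the corresponding set K. Generate its labels and their boundaries by (3), using the shape that the assignment describes. Omit any label that is ill-formed, and any boundary term that is not a listed label of the correct degree. Finally, delete each label γ of degree 2 for which ∂²γ ≠ 0 over ℤ.

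The result G′ is a template. It is a complex by the last step, and every boundary term carries a restriction of the constraint set it came from. For the sets K that occur, the procedure reproduces G exactly. The other sets K have no solutions. Hence |G′| = |G|.

The template G′ is computed in polynomial time and has polynomially many cells, slots and constraints. A cell of (G′)♯ is specified by a cell of G′, at most two tests, at most two variables, and at most six slots with an interval of {0,1} in each. So (G′)♯ has polynomially many cells, and formula (1) gives its two matrices in polynomial time. Their entries have degree at most 2.

By Lemma 4,

$$H((G')^\sharp)\cong H(|G'|)\cong H(\tilde C).$$

By Lemma 7 and §6.1, this space has dimension 1 if w ∈ 𝓛 and 0 otherwise. This proves Theorem 3, and with it Theorem 1. ∎

## 7. Proof of Theorem 2

Hardness follows from Theorem 1. The upper bound for primality is recorded in [GOS]. We give an argument that also covers radicality.

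Introducing one variable for each gate of a circuit does not change the quotient ring. So we may assume that I = (f₁,…,fₘ) ⊆ S = ℚ[x₁,…,xₙ] has explicit generators of degree at most 2. Since ℚ is perfect, I is radical if and only if its extension to ℂ is radical.

**A criterion.** Let ρ range over the subsets of the generators. Let Δ range over the |ρ| × |ρ| minors of the Jacobian matrix of ρ, with Δ = 1 for ρ = ∅. Put

$$J=\sum_{\rho,\Delta}\Delta\cdot\big((\rho):I\big).$$

A prime 𝔭 ⊇ I fails to contain J exactly when some ρ generates $I_{\mathfrak p}$ and has Jacobian rank |ρ| modulo 𝔭. By the Jacobian criterion [E, Theorem 16.19] and Nakayama's lemma, this happens exactly when $(S/I)_{\mathfrak p}$ is regular.

A Noetherian ring is reduced exactly when its localizations at all associated primes are regular. Indeed, a regular local ring of depth zero is a field, and the ring embeds in the product of these localizations. Conversely, in a reduced ring these localizations are fields.

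Thus I is radical if and only if no associated prime of S/I contains J. This is equivalent to (I : J) = I.

**Its complexity.** We use Hermann's bounds [A, §3]. Consider ℓ linear equations over S whose coefficients have degree at most d. The solutions of the homogeneous system are generated in degree at most $(2\ell d)^{2^{O(n)}}$. The same bound, with ℓ = 1, holds for the multipliers in ideal membership.

Call a quantity *large* if it is at most $2^{2^{p}}$, with p polynomial in the input length. Hermann's bound is large whenever ℓ and d are large. Consequently each of the following three stages is rational linear algebra on data of large size:

1. Compute generators of all the ideals ((ρ) : I), and hence of J.
2. Compute generators of (I : J).
3. Test those generators for membership in I.

Determinants, ranks and kernel bases over ℚ can be computed in space polylogarithmic in the size of the data [BGH, Mu]. We compose the three stages by recomputing intermediate bits when they are needed. This decides radicality in exponential space.

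Finally, the extension of I to ℂ is prime if and only if it is radical and its zero set has exactly one irreducible component. The irreducible components of a complex variety defined over ℚ can be counted in polynomial space [BS]. ∎

**Remark.** The ideals in Theorem 1 need not be homogeneous in the standard grading. We do not determine the complexity of primality under that restriction.
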